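\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{claim}{Claim}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Smith's conjecture on longest cycles holds up to an additive constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Smith's conjecture predicts that two longest cycles of a $k$-connected graph always have at least $k$ common vertices. Ma, Ning and Zhao recently proved the lower bound $k/600$. We prove the lower bound $k-2$ for all sufficiently large $k$, with no restriction on the order of the graph. The same bound follows for longest paths.
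\end{abstract}

\section{Introduction}
Two longest cycles of a $2$-connected graph meet in at least two vertices. The following conjecture, recorded by Gr\"otschel~\cite{Gro} in 1984, describes how the intersection should grow with the connectivity.

\begin{conjecture}[Smith's conjecture]\label{conj:smith}
If $k\ge2$ and $X,Y$ are longest cycles of a $k$-connected graph, then $|V(X)\cap V(Y)|\ge k$.
\end{conjecture}

\noindent The graph $K_{k,2k}$ shows that $k$ cannot be replaced by $k+1$. The conjecture holds for $k\le8$ by work of Gr\"otschel~\cite{Gro} and of Stewart and Thompson~\cite{ST}. Guti\'errez~\cite{Gut}, improving on~\cite{GV}, proved it for graphs with at most $9k-30$ vertices.

For general graphs, G.~Chen, Faudree and Gould~\cite{CFG} obtained the lower bound $\Omega(k^{3/5})$. The exponent was raised to $5/8$ by Groenland, Longbrake, Steiner, Turcotte and Yepremyan~\cite{GLSTY}, to $2/3$ by Ma and Zhao~\cite{MZ}, and to $8/11$ by D.~Chen~\cite{Chen}. Ma, Ning and Zhao~\cite{MNZ} then proved the linear bound $k/600$. They remark that the best constant known to them is about $1/20$.

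Our main result comes within two vertices of the conjecture.

\begin{thm}\label{thm:main}
There is an integer $k_0$ such that, for every $k\ge k_0$, any two longest cycles of a $k$-connected graph have at least $k-2$ common vertices.
\end{thm}

In particular, the lower bound $k-O(1)$ holds for all $k$. One ingredient of the proof is a version of the amplifier theorem of~\cite{MNZ} in which the ratio $1/6$ becomes $1-\varepsilon$ (Theorem~\ref{thm:amp}). It leads to the bound $(1-o(1))k$ and to a description of the nearly extremal configurations. A stability argument then reduces the error to two.

Section~\ref{sec:prelim} collects preliminaries, and Section~\ref{sec:sketch} outlines the proof. Section~\ref{sec:amp} proves the amplifier theorem. Section~\ref{sec:fans} studies fans from a path to a longest cycle, and Section~\ref{sec:asym} derives the asymptotic result. Section~\ref{sec:close} shows how to close a few paths into a long cycle. We prove Theorem~\ref{thm:main} in Section~\ref{sec:complete}, and treat longest paths in the last section.

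\section{Preliminaries}\label{sec:prelim}
Graphs are finite and simple, except for some auxiliary multigraphs. We write $|P|$ for the number of edges of a path or cycle $P$. For $u,v\in V(P)$, the subpath between them is $P[u,v]$, and a round bracket means that the corresponding end is deleted. An \emph{$(A,B)$-path} has one end in $A$, the other in $B$, and no internal vertex in $A\cup B$. We use Menger's theorem freely, as well as the fact that a path with both ends in a block lies in that block.

Let $I$ be a vertex or a path, and let $T$ be disjoint from $I$. A \emph{fan} from $I$ to $T$ is a family of $(I,T)$-paths that are pairwise disjoint outside $I$. Their ends in $T$ are its \emph{tips}. If $T$ is a cycle, the subpaths of $T$ between consecutive tips are the \emph{gaps} of the fan.

Let $X$ be a longest cycle of $G$. An \emph{ear} is a path that meets $X$ exactly in its two distinct ends $x,y$. By the maximality of $X$, its length is at most $\dist_X(x,y)$. Consequently, if a block $B$ of $G-X$ contains a cycle $D$, and two disjoint $(B,X)$-paths end at $x$ and $y$, then
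\begin{equation}\label{eq:block}
\dist_X(x,y)\ge |D|/2 .
\end{equation}

When $G$ is $k$-connected, we write $c$ for its circumference and put
\[
\ell:=c/k.
\]
Theorem~\ref{thm:main} is trivial for Hamiltonian graphs, so all $k$-connected graphs below are assumed to be non-Hamiltonian. Dirac's theorem~\cite{Dirac} then gives $c\ge2k$, that is, $\ell\ge2$.

We need two results of Ma, Ning and Zhao.

\begin{thm}[{\cite[Theorem 4.2]{MNZ}}]\label{thm:sixth}
Let $P$ be an $(a,b)$-path in a multigraph with three internally disjoint $(a,b)$-paths. Then some cycle through $a$ and $b$ contains at least $|P|/6$ edges of $P$.
\end{thm}

\begin{lemma}[{\cite[Lemma 4.3]{MNZ}}]\label{lem:sixth}
Let $P$ be an $(a,b)$-path in a graph $H$, and let $Q$ be a nontrivial subpath avoiding the first two and the last two vertices of $P$. Suppose that $H-v$ has two disjoint $(P[a,v),P(v,b])$-paths for every $v\in V(Q)$. Then some cycle of $H$ contains at least $|Q|/6$ edges of $Q$.
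\end{lemma}

\section{Proof sketch for Theorem~\ref{thm:main}}\label{sec:sketch}
This section is informal. Let $X,Y$ be longest cycles, let $S=V(X)\cap V(Y)$, and suppose that $|S|<k$. The set $S$ cuts each cycle into \emph{segments} of average length greater than $\ell$.

Take a fan to $X$ near each end of a segment $P$ of $Y$. These fans may cross $P$ many times. The amplifier theorem nevertheless joins almost every pair of their tips by an ear nearly as long as $P$. A fan with $k$ tips has gaps of average length $\ell$. Two suitable segments therefore give two crossing ears, which can be inserted into $X$ at a cost of at most about $2\ell$. Since $X$ is longest, almost all segments have length close to $\ell$, and the tips of their fans are almost evenly spaced on $X$.

Even spacing has a useful consequence. Suppose that a few disjoint paths contain most of $X$, and that their ends have such fans. Then the paths can be closed into a cycle at a cost of about $\ell$ each. This rules out certain paths of $G-S$ that are noticeably longer than $\ell$.

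Finally, if $|S|\le k-3$, then $G-S$ is $3$-connected. We use this to find such a path. It consists of two half-segments and, if necessary, a detour of length at least $\ell/40$ through a third segment.

\section{Amplifiers with ratio close to one}\label{sec:amp}
Bondy and Locke~\cite{BL} showed that a $3$-connected graph with a path of length $p$ has a cycle of length at least $2p/5$. Locke~\cite{Locke} obtained the ratio $(2k-4)/(3k-4)$ for $k$-connected graphs. Theorem~\ref{thm:sixth} assumes only that the two ends of the path are well connected, and we need a result of this local kind.

\begin{thm}\label{thm:amp}
For every $\varepsilon>0$ there is an integer $j$ with the following property. If $P$ is an $(a,b)$-path in a multigraph $H$ with $j$ internally disjoint $(a,b)$-paths, then some cycle of $H$ contains at least $(1-\varepsilon)|P|$ edges of $P$.
\end{thm}

Later sections use only the following consequence.

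\begin{cor}\label{cor:amp}
For all $\varepsilon>0$ and $f\ge0$ there is $j=j(\varepsilon,f)$ with the following property. Let $R$ be an $(a,b)$-path in a multigraph. Let its edges have nonnegative weights with sum $w$, and let at most $f$ of them be declared \emph{forced}. All other edges of the multigraph have weight zero.
\begin{itemize}
\item[(1)] If there are $j$ internally disjoint $(a,b)$-paths, then some cycle contains all forced edges and has weight at least $(1-\varepsilon)w$.
\item[(2)] Let $I$ be a possibly trivial subpath of $R-a$ that ends at $b$, has weight zero and has no forced edge. Let $\Phi$ be a fan from $I$ to a set disjoint from $R$. Then, for all but fewer than $j$ tips $x$, some $(a,x)$-path in $R\cup\Phi$ contains all forced edges and has weight at least $(1-\varepsilon)w$.
\end{itemize}
\end{cor}

\begin{proof}
We may assume that $w>0$ and $\varepsilon<1$. For (1), add $w$ to the weight of each forced edge. Subdivide the edges of $R$ nearly in proportion to their weights, and apply Theorem~\ref{thm:amp} with $\varepsilon/(f+2)$. The weight lost is at most $\varepsilon w<w$, so no forced edge is lost. For (2), contract $I$ to $b$, take any $j$ tips, and join a new vertex $z$ to these tips and to $a$. Applying (1) to $za\cup R$, with $za$ forced, gives the required path to one of these tips.
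\end{proof}

We first cover most of $P$ by disjoint cycles, and then merge them along pairs of paths with nearby ends. This general strategy is also used by Ma and Zhao~\cite{MZ2}, who build on work of Segal and Verstra\"ete. They assume an expansion-type condition. In its absence, we choose the cycles together with a decomposition of bounded width.

For the rest of this section, call the given internally disjoint paths \emph{rails}. Subdivide each edge of $P$ once, delete everything outside $P$ and the rails, and suppress the vertices outside $P$. If $ab$ is now an edge, we are done. So assume that $H$ is simple, $V(H)=V(P)$, and $ab\notin E(H)$. Edges outside $P$ are \emph{chords}, and vertices other than $a,b$ are \emph{inner}. Orient $P$ from $a$ to $b$, write $x^+$ for the successor of $x$, and put $n=|P|$.

\subsection{Cycles through a few given edges}
The next lemma is a local relative of a theorem of H\"aggkvist and Thomassen~\cite{HT}. Its proof uses the rotations of P\'osa~\cite{Posa}.

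\begin{lemma}\label{lem:few}
If $F\subseteq E(P)$ and there are at least $6|F|+8$ rails, then some cycle contains $F$.
\end{lemma}

\begin{proof}
Suppose not, and let $F'$ consist of $F$ and the first edge of $P$. Consider two operations on a path from $a$ to a vertex $v$. The first deletes $v$. The second adds a chord $vw$, where $w\ne a$ is on the path, and deletes the edge following $w$. Neither may delete an edge of $F'$. Let $U$ be the set of last vertices of paths obtainable from $P$. The edge deleted by an operation is incident with the new last vertex. Hence an edge of $P$ with no end in $U$ is never deleted.

We claim that each component $J$ of the subgraph of $P$ induced by $U$ contains an end of an edge of $F'$. Take a shortest sequence of operations producing a last vertex in $J$. Apart from the edge deleted in the final operation, all edges of $P$ meeting $J$ are still present. Repeating the first operation therefore moves the last vertex along $P$, inside $J$, until an edge of $F'$ is reached. This proves the claim, so there are at most $2|F'|$ components.

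Let a chord join $v\in U$ to $w\notin U$. Then $w\ne a$, as otherwise some cycle contains $F'$. The second operation shows that $w$ is incident with $F'$ or has a neighbour along $P$ in $U$. So $U$ has at most $6|F'|$ neighbours outside $U$. Every rail, except possibly one through the first edge of $P$, has such a neighbour as an internal vertex. This is a contradiction.
\end{proof}

\subsection{A decomposition of bounded width}
Fix $\varepsilon>0$ and an integer $M$, and suppose that there are more than $M$ rails. We partition the inner vertices into subpaths called \emph{cells}. During the construction we mark some vertices of the rails as \emph{erased}; this does not change $H$. The other vertices of the rails \emph{survive}.

Run stages $\lambda=n-1,n-2,\dots,1$. In stage $\lambda$, repeat the following for as long as possible. Choose a subpath with $\lambda$ unassigned inner vertices whose surviving vertices lie on at most $M$ rails, and make it a cell. On each of these rails, call the first and last surviving vertices in the cell its \emph{gates}, and erase all vertices of the rail strictly between them.

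Each cell has at most $2M$ gates. A cell is \emph{rich} if it contained surviving vertices of at least $M$ rails at the start of its stage. For a rich cell, choose $M$ such vertices on distinct rails and call them its \emph{witnesses}. The cells have three properties.
\begin{itemize}
\item[(C1)] A cell that is not rich is next to a larger rich cell on $P$.
\item[(C2)] If there are at least $\sigma M$ rails, then no union of fewer than $\sigma$ cells separates $a$ from $b$.
\item[(C3)] Follow a rail from a witness to another inner vertex $y$. If the cell of $y$ is larger than the cell of every earlier vertex of this route, then $y$ is a gate.
\end{itemize}
For (C1), suppose that an inner vertex next to a cell of size $\lambda$ was unassigned at the start of stage $\lambda$. The cell together with this vertex could not be chosen at the end of stage $\lambda+1$, so the cell is rich. Thus a cell next to a non-rich cell is larger than it, and is rich for the same reason. For (C2), consecutive final survivors of a rail are adjacent or lie in one cell, and each cell contains final survivors of at most $M$ rails. For (C3), consider the erasures up to and including the formation of the cell of $y$. None of them erases the witness, and none uses an earlier vertex of the route as a gate. So $y$ survives them all, and hence is a gate.

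In the next lemma, intervals are intervals of integers.

\begin{lemma}\label{lem:decomp}
There is $\sigma=\sigma(\varepsilon)$ such that the following holds when there are at least $\sigma M$ rails. There are a family $\mathcal C$ of disjoint cycles, one of which contains $a$ and $b$, an integer $r\ge1$, and a partition of $V(H)$ into \emph{pieces}. Each piece $Q$ has an interval $I(Q)\subseteq[0,r]$ and at most three \emph{marks} in $I(Q)$, including both ends of $I(Q)$. Moreover:
\begin{itemize}
\item[(1)] All but $\varepsilon n/2$ edges of $P$ lie on cycles of $\mathcal C$ that contain a rich cell.
\item[(2)] The sets $\{a\}$ and $\{b\}$ are pieces with intervals $\{0\}$ and $\{r\}$. Each piece is the vertex set of a subpath of a cycle of $\mathcal C$, or else is disjoint from all these cycles. Pieces of the latter kind are pairwise nonadjacent, and their intervals have two elements.
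\item[(3)] Adjacent pieces have intersecting intervals. Each integer lies in at most $\sigma$ of the intervals.
\item[(4)] Suppose that an interval $W$ meets $I(Q)$ but contains no mark of $Q$. Then either $Q$ is a single vertex, or $Q$ lies in a cell larger than every cell that meets a piece $Q'$ with $I(Q')\subseteq W$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $s=\lceil20/\varepsilon\rceil$, and let $\sigma$ be a sufficiently large absolute multiple of $s$. Write $d(x)$ for the size of the cell containing $x$.

\medskip\noindent\textbf{Step 1: a search process.}
The process runs in time, and inner vertices are \emph{hit} according to the rules below. Let $h(x)$ be the first time at which $x$, or a later vertex of its cell, is hit. The vertex $x$ \emph{burns} at time $f(x)=h(x)+d(x)$. It is \emph{open} from time $e(x)=\max\{f(x),f(x^+)\}$, where $f(b)=\infty$. The vertex $a$ is always open, and $a^+$ is hit at time $0$. When the first vertex of a cell burns, its predecessor is hit, if that is an inner vertex.

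A cell of size $d$ is \emph{busy} for $d$ time units after its first hit, and for $d$ time units after the first hit of its last vertex. Time is divided into rounds, starting at $0$. At the start of a round, we stop if a chord joins $b$ to an open vertex. Otherwise, each inner vertex joined by a chord to an open vertex is hit. The next round starts as soon as at most $s$ cells are busy. No hits take place at or after the stopping time, and undefined times are $\infty$.

Consider the start of a round, before its hits along chords. Call a cell \emph{complete} if all its vertices are burnt, and \emph{partial} if it has been hit but is not complete. If a cell has been hit and is not busy, then the preceding cell, if any, is complete or busy. It follows that
\begin{equation}\label{eq:runs}
\text{the complete cells form at most $s+1$ runs along $P$, and at most $3s+2$ cells are partial.}
\end{equation}
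Suppose that we do not stop. Then $a$ is separated from $b$ by the partial cells, the end cells of the runs, the first cell of $P$, and the cells now hit for the first time. Indeed, all vertices of the other complete cells are open. By (C2), more than $s$ cells are hit for the first time. Thus more than $s$ cells are busy throughout the process, and it stops by time $2n/s$.

\medskip\noindent\textbf{Step 2: the cycles.}
Let an inner vertex $u$ be open at the start $T$ of a round. Suppose that $x\ne a^+$ has finite $h(x)$ and is not hit along a chord at time $h(x)$. Then either $x^+$ is in the same cell and $h(x^+)=h(x)$, or $x$ is last in its cell and $h(x)=f(x^+)$. Hence there is a first vertex $v$ after $u$ that is hit along a chord at time $T'=h(v)$. Every $x\in P(u,v]$ satisfies $T'\le h(x)<f(x)\le T$, and the cells meeting $P(u,v]$ have total size at most $T-T'$. The other end of the chord is open at time $T'$.

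Start from the chord at $b$ and repeat this argument until $a$ is reached. We obtain starting times of rounds $0=T_0<\dots<T_r\le2n/s$ and chords $u_iv_{i+1}$ for $0\le i\le r$, where $u_0=a$ and $v_{r+1}=b$. For $1\le i\le r$ we have
\begin{equation}\label{eq:times}
T_{i-1}\le h(x)<f(x)\le T_i\qquad\text{for all }x\in P(u_i,v_i].
\end{equation}
In particular, the paths $P(u_i,v_i]$ are disjoint. Delete from $P$ the edges and internal vertices of each $P[u_i,v_i]$, and add the chords, directed from $u_i$ to $v_{i+1}$. No chord is added in both directions, since $h(u_i)<h(v_{i+1})$ for $0<i<r$. Each remaining inner vertex has indegree and outdegree one, two edges leave $a$, and two enter $b$. This gives the family $\mathcal C$.

Call a cell \emph{touched} if it meets some $P(u_i,v_i]$. The touched cells have total size at most $2n/s$, and consecutive untouched cells lie on one cycle. By (C1), at most $6n/s+1\le\varepsilon n/2$ edges are exceptional in (1).

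\medskip\noindent\textbf{Step 3: the pieces.}
For a set $Q$ of inner vertices, let $I(Q)=[p,q]$ be defined as follows. The index $p$ is the largest with $T_p\le\min_Qh$. The index $q$ is the smallest with $T_q\ge\max_Qe$, and $q=r$ if there is none. If a vertex is open at time $T_i$ with $i<r$, then it is not adjacent to $b$, and each inner neighbour $y$ has $h(y)\le T_i$. Hence adjacent sets have intersecting intervals.

Make each nonempty $P(u_i,v_i)$ a piece. Its interval is $\{i-1,i\}$. Suppose that a chord joins it to $y\in P(u_{i'},v_{i'})$ with $i'>i$. Then $y$ is hit along this chord by time $T_i\le h(y)$, contrary to the choice of $v_{i'}$. So these pieces are pairwise nonadjacent.

The function $h$ is nondecreasing along each cell. Split a cell of size $d$ into \emph{batches} according to the value $t=\lfloor h/d\rfloor$, which may be $\infty$. In each batch, remove the edges and vertices deleted in Step~2, and detach the last vertex. Call the resulting subpaths \emph{fragments}. By~\eqref{eq:times}, a batch meets at most one $P(u_i,v_i]$, so it gives at most three fragments.

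Suppose that $i$ is an internal point of the interval of a fragment. There are two possibilities at time $T_i$. The fragment may be a single burnt vertex with an unburnt successor. Otherwise its cell is partial and $td<T_i<(t+2)d$. By~\eqref{eq:runs}, there are $O(s)$ such fragments. Make each fragment whose interval has at least three elements a piece. Each integer then lies in $O(s)$ of their intervals.

Consider the remaining fragments whose intervals start at $i$. Their union is obtained from $\{x:T_i\le h(x)<T_{i+1}\}$, or from $\{x:h(x)=\infty\}$ if $i=r$, by removing $O(s)$ pieces already defined. By~\eqref{eq:runs} and~\eqref{eq:times}, the undeleted edges of $P$ divide this union into $O(s)$ subpaths. Make these subpaths pieces. Their intervals lie in $\{i,i+1\}$. This proves (2) and (3).

It remains to choose the third marks. Let $Q$ be a piece with at least two vertices and $|I(Q)|\ge3$. It is a fragment avoiding the last vertex of its batch, so $td\le\min_Qh<(t+1)d$ and $\max_Qe<(t+2)d$. Mark the largest $i\in I(Q)$ with $T_i\le(t+1)d$. If $W=[p,q]$ meets $I(Q)$ and contains no mark, then $[T_p,T_q]$ lies in $(td,(t+1)d)$ or in $((t+1)d,(t+2)d)$. Every vertex $x$ of a piece with interval inside $W$ therefore has $d(x)\le T_q-T_p<d$. This proves (4).
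\end{proof}

\subsection{Merging the cycles}
\begin{lemma}\label{lem:merge}
Let $M$ be sufficiently large in terms of $\varepsilon$, and suppose that there are at least $\sigma M$ rails. Then at most $2\sigma$ disjoint cycles cover all but $\varepsilon n$ edges of $P$, and each of them meets the interiors of at least $M/2$ rails.
\end{lemma}

\begin{proof}
Choose $\delta>0$ small in terms of $\varepsilon$ and $\sigma$, and then choose $K$ large. Put $N_t=3K(20\sigma^2)^t$ and assume that $M\ge10\sigma N_{\sigma+1}$. Apply Lemma~\ref{lem:decomp}.

\medskip\noindent\textbf{Step 1: planning the merges.}
We maintain disjoint subfamilies of $\mathcal C$, called \emph{clusters}. Initially each cycle forms a cluster. Clusters will be merged or discarded, but no cycle is changed in this step. The \emph{span} of a cluster $D$ is the union of the intervals of its pieces. It will always be an interval $[p,q]$, and we put $W(D)=[p-1,q+1]$. Each integer lies in at most $\sigma$ spans. Call $D$ \emph{wide} if $W(D)\supseteq[0,r]$. Call it \emph{minimal} if it is not wide and its span properly contains the span of no other current cluster. The cluster containing $a$ and $b$ is wide, and at most $2\sigma$ clusters are wide.

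A vertex is \emph{live} if it belongs to a cluster that has not been discarded. A \emph{link} is a nontrivial subpath of a rail whose ends are its only live vertices. A \emph{link from $D$} is a link directed away from an end that is an inner vertex belonging to $D$. Such a link is
\begin{itemize}
\item \emph{deep} if it ends at $a$, at $b$, or in a piece whose interval meets $W(D)$ but has no mark in $W(D)$; the interval of such a piece contains $W(D)$;
\item \emph{shallow} if it ends outside $D$ and is not deep;
\item \emph{long} if it passes through a piece of a discarded cluster whose interval contains $p-1$ or $q+1$.
\end{itemize}
Suppose that a link from $D$ is not long. By Lemma~\ref{lem:decomp}(2) and (3), the pieces containing its internal vertices have intervals inside $W(D)$. The interval of the piece in which it ends therefore meets $W(D)$.

There are phases $t=1,\dots,\sigma+1$. In phase $t$, apply the following rules for as long as possible.
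\begin{itemize}
\item[(M1)] If at least $N_t$ links from a minimal cluster $D$ are shallow, merge $D$ with the cluster $D'$ specified below.
\item[(M2)] If at least $M/(2\sigma)$ deep links from a minimal cluster $D$ end at gates in one piece $Q$, merge $D$ with the cluster $D'$ containing $Q$.
\end{itemize}
End the phase by discarding all minimal clusters simultaneously.

\begin{claim}\label{cl:long}
During phase $t$, at most $2\sigma N_{t-1}$ links from any cluster $D$ are long.
\end{claim}

Let a link $L$ from $D$ pass through a discarded piece whose interval contains $q+1$. Among the clusters that $L$ meets in such a piece, let $D^*$ be one discarded last. Go backwards along $L$ from its first vertex in $D^*$. This gives a link $L^*$ from $D^*$ as it was just before $D^*$ was discarded, and $L^*$ ends at an inner vertex $y$.

If $L^*$ were deep, the interval of the piece of $y$ would contain $W(D^*)$, and hence $q+1$. Then $y$ would not belong to $D$, so it would be an internal vertex of $L$. Its cluster was not minimal when $D^*$ was discarded, so it was discarded later. This contradicts the choice of $D^*$. Thus $L^*$ is one of fewer than $N_{t-1}$ shallow links from $D^*$. There are at most $\sigma$ choices for $D^*$, and $L^*$ determines $L$. The argument for $p-1$ is the same, which proves the claim.

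\medskip
The \emph{window} of a merge $\mu$ is $W_\mu=W(D)\cap W(D')$. Its \emph{support} $Z_\mu$ is the union of the pieces of $D$ and $D'$ that have a mark in $W_\mu$, together with $Q$ in case (M2). For each merge we \emph{reserve} $K$ disjoint links between $D$ and $D'$ with ends in $Z_\mu$. An inner vertex is an end of at most two links, so it suffices to find $3K$ such links with inner ends. This is immediate for (M2).

In case (M1), each shallow link that is not long ends in a cluster whose span meets $W(D)$. By minimality, that span contains $p-1$, $p$, $q$ or $q+1$. So there are at most $4\sigma$ such clusters. By Claim~\ref{cl:long}, one of them, $D'$, receives at least
\[
\frac{N_t-2\sigma N_{t-1}}{4\sigma}-2\sigma N_{t-1}\ge3K
\]
shallow links that are long neither from $D$ nor from $D'$. Their end pieces in $D'$ have a mark in $W(D)$, and hence in $W_\mu$. Their end pieces in $D$ have intervals that meet $W_\mu$ and lie inside $W(D)$. Since $W_\mu$ contains an end of $W(D)$, these pieces also have a mark in $W_\mu$. Under both rules the new span is an interval.

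\begin{claim}\label{cl:rich}
No discarded cluster contains a rich cell, and all clusters left at the end are wide.
\end{claim}

Suppose that a minimal cluster $D$ contains a rich cell when neither rule applies in phase $t$. Assume that $r\notin W(D)$; the case $0\notin W(D)$ is symmetric. From each of the $M$ witnesses, follow its rail towards $b$ to the first live vertex $y$ outside $D$. Ignore the routes that contain a long link or end with a shallow link. Each remaining route ends in one of the at most $\sigma$ pieces whose interval contains $W(D)$ and has no mark in it. Ignore also the at most $\sigma$ routes for which this piece is a single vertex. At least $M/2$ routes remain. On each of them, all vertices before $y$ lie in pieces with intervals inside $W(D)$. By Lemma~\ref{lem:decomp}(4) and (C3), $y$ is a gate. Hence (M2) applies, a contradiction.

If a cluster that is not wide survives a phase, its span contains the span of a cluster discarded in that phase. If it survived all phases, we would obtain $\sigma+1$ disjoint clusters with nested spans. This contradicts Lemma~\ref{lem:decomp}(3), and proves the claim.

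\begin{claim}\label{cl:overlap}
Each integer lies in at most $3\sigma$ windows, and each piece lies in at most $17\sigma$ supports. Each support meets $O(\sigma^2)$ supports of later merges.
\end{claim}

If $i\in W_\mu$, then $\mu$ joins two clusters whose spans meet $[i-1,i+1]$. This happens at most $3\sigma$ times. So a piece lies in at most $9\sigma$ supports because of its marks. A piece $Q$ in (M2) lies in one cell, so at most $4M$ links end at its gates. After a merge, the links counted in (M2) stay within one cluster. Thus $Q$ plays this role at most $8\sigma$ times.

Finally, let $D$ be the minimal cluster of $\mu$, with span $[p,q]$. At that time at most $6\sigma$ spans meet $[p-2,q+2]$. Hence at most $6\sigma$ later windows meet $W(D)$. Any other later support can meet $Z_\mu$ only in one of the at most $2\sigma$ pieces whose interval contains an end of $W(D)$. This proves the claim.

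\medskip\noindent\textbf{Step 2: performing the merges.}
Keep only the final clusters that contain a rich cell, and the merges that formed them. Their reserved links are internally disjoint from each other and from these clusters. We \emph{protect} the set of $2K$ ends reserved for each merge, and one set of $M$ witnesses in each final cluster. We perform the merges in order, representing each cluster by a single cycle. An inserted link is regarded as one edge. No protected set will lose more than a quarter of its vertices before it is needed.

Consider a merge $\mu$ and its two current cycles. We first show that their vertices in $Z_\mu$ form $O(\sigma^2)$ subpaths. By Claim~\ref{cl:overlap}, each piece is left by $O(\sigma)$ cycle edges. So $O(\sigma^2)$ cycle edges leave pieces whose interval contains an end of $W_\mu$. Any other cycle edge leaving $Z_\mu$ joins a piece with interval inside $W_\mu$ to a piece with interval disjoint from $W_\mu$. It is therefore a link inserted by a merge whose window contains an end of $W_\mu$. There are $O(\sigma)$ such links.

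Give each $v\in Z_\mu$ the mass
\[
\frac1{|Z_\mu|}+\sum_{A\ni v}\frac1{|A\cap Z_\mu|},
\]
where $A$ ranges over the protected sets of later merges and of final clusters. The total mass is $O(\sigma^2)$. Cut the subpaths above into $O(\sigma^2/\delta)$ subpaths whose interiors have mass at most $\delta$. At least $K/2$ reserved links of $\mu$ still have both ends on the cycles. Since $K$ is large, two of them join the same two subpaths. Insert these two links and delete the parts of the subpaths between their ends. This merges the two cycles.

The merge deletes at most $2\delta|Z_\mu|+2\le3\delta|Z_\mu|$ edges of the original cycles. It deletes at most $2\delta|A\cap Z_\mu|$ vertices of each set $A$ above. By Claim~\ref{cl:overlap}, all merges together delete at most $51\sigma\delta(n+1)\le\varepsilon n/2$ such edges. They delete at most $34\sigma\delta|A|\le|A|/4$ vertices of $A$ before it is needed. Lemma~\ref{lem:decomp}(1) and Claim~\ref{cl:rich} complete the proof.
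\end{proof}

\begin{proof}[\normalfont\textbf{Proof of Theorem~\ref{thm:amp}}]
Apply Lemma~\ref{lem:merge} with $\varepsilon/2$. On each resulting cycle, protect at least $M/2$ inner vertices on distinct rails. Let $\kappa$ be large in terms of $\varepsilon$; it does not depend on $M$. If $\kappa$ disjoint paths join one cycle to the union of the others, then $\kappa/(2\sigma)$ of them join the same two cycles. Merge these cycles as in Step~2, using $V(H)$ as the support. There are at most $2\sigma$ such merges. We can arrange that together they lose at most $\varepsilon n/2$ edges of $P$ and at most half of each protected set.

If one cycle remains, we are done. Otherwise a set $S_1$ of fewer than $\kappa$ vertices separates one cycle from the others. There are then two disjoint unions of components of $H-S_1-\{a,b\}$, each containing the interiors of at least $M/4-\kappa$ rails. Let $V_1$ be the smaller one. Keep only the rails with interiors in $V_1$, and delete the chords of the other rails.

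Repeat this argument. At step $i$, choose the union that contains at most half of $V_{i-1}$, and let $V_i$ be its intersection with $V_{i-1}$. Let $t=\lceil\log_2(4/\varepsilon)\rceil$. If $j$ is large enough, we either find the required cycle or complete $t$ steps with at least $6t\kappa+20$ rails left. In the latter case at most $\varepsilon n$ edges of $P$ meet $V_t$. Each component of $P-V_t$ meets $\{a,b\}\cup S_1\cup\dots\cup S_t$, so there are at most $t\kappa+2$ components. Their internal vertices now have degree two. Lemma~\ref{lem:few}, applied to one edge from each nontrivial component, gives a cycle containing all their edges.
\end{proof}

\section{Fans to a longest cycle}\label{sec:fans}
Throughout this section, $X$ is a longest cycle of $G$, and $H=G-X$. The tips of a single fan may be very close together on $X$. We show that this cannot happen for all the fans from a long path taken together. The first proof cuts the path at separations of order at most two, an idea from~\cite[Section 6]{MNZ}.

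\begin{lemma}\label{lem:volume}
There is an absolute constant $0<\alpha<1$ with the following property. Let $E$ be a path in $H$ with $p$ vertices, let $A\subseteq V(X)$, and let $h\ge100$. Suppose that every vertex of $E$ has a fan to $X$ with at least $h$ tips, all in $A$. Then at least $\alpha hp$ vertices of $X$ are within distance $p$ of $A$ along $X$.
\end{lemma}

\begin{proof}
Let $a,b$ be the ends of $E$. Call $v\in V(E)$ \emph{weak} if $H$ has a separation $(A_v,B_v)$ of order at most two with $E[a,v]\subseteq A_v$ and $E[v,b]\subseteq B_v$. The first two and last two vertices are weak. If $v$ is not weak, then $H-v$ has two disjoint $(E[a,v),E(v,b])$-paths. For each weak $v$, choose the separation with minimum order and then with $B_v$ minimal. If $v$ precedes $v'$, then submodularity, applied to $(A_v\cap A_{v'},B_v\cup B_{v'})$ and $(A_v\cup A_{v'},B_v\cap B_{v'})$, gives $B_{v'}\subseteq B_v$.

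Split $E$ into consecutive subpaths $E_1,\dots,E_t$. Each starts at a weak vertex and contains at most $19$ weak vertices, and at least $10$ if $t>1$. Let $n_i=|V(E_i)|$. For $2\le i\le t$, let $(A_i,B_i)$ be the separation at the first vertex of $E_i$, and put $A_1=B_{t+1}=\emptyset$. The sets $R_i=V(H)\setminus(A_i\cup B_{i+1})$ are disjoint, and each has at most four neighbours in $H-R_i$. Also, $R_i\cap V(E)$ consists of all but at most four vertices of $E_i$. For each vertex of this set, keep the at least $h/2$ fan paths that lie in $R_i$ apart from their tips.

For each $i$ we give weights $\omega_i(x)\le n_i$ to some of these tips. We require that $\sum_x\omega_i(x)=\Omega(hn_i)$, and that
\begin{equation}\label{eq:isolate}
\omega_i(x)=O(\dist_X(x,y))\quad\text{for every $y\ne x$ that receives a weight for some index.}
\end{equation}
Weights equal to $1$ satisfy~\eqref{eq:isolate} automatically. If $n_i\le10^4$, give weight $1$ to the tips of one fan.

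Suppose that $n_i>10^4$. Apply Lemma~\ref{lem:sixth} to the longest run of vertices of $E_i$ that are not weak. It gives a cycle $D$ containing a set $V_0$ of at least $n_i/200$ vertices of $E_i\cap R_i$. Let $B$ be the block containing $D$. For a kept path from $V_0$ with tip $x$, call its last vertex in $B$ an \emph{exit} of $x$. Select all tips with at least two exits. For each vertex that is the only exit of some tip, select one such tip as well.

If fewer than $h/4$ tips are selected, then each $v\in V_0$ has at least $h/4$ tips whose only exit is $v$. Give all these tips weight $1$. Otherwise give weight $n_i$ to the selected tips, omitting the at most two whose only exit is an end of the subpath $E\cap B$. We check~\eqref{eq:isolate} in this case. If $y$ is weighted for the same index, then $x$ and $y$ have distinct exits. If $y$ is weighted for $i'\ne i$, follow its fan path backwards to $E$, and then follow $E$ towards $B$. This route first meets $B$ in $R_{i'}$ or at an end of $E\cap B$, so $x$ has an exit different from that vertex. Paths leaving a block at distinct vertices are disjoint. Hence~\eqref{eq:block} gives~\eqref{eq:isolate}.

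Put $\omega=\sum_i\omega_i$. Let $x\ne y$ be weighted, and let $y$ be weighted for $i'$. If $x$ is weighted for $i\ne i'$, there is an ear from $x$ to $y$ containing every $E_{i''}$ with $i''$ strictly between $i$ and $i'$. Apply this to the first and last indices for which $x$ is weighted. Use~\eqref{eq:isolate} for those two indices and for $i'$. We obtain $\omega(x)\le C\dist_X(x,y)$ for an absolute constant $C\ge1$. The sets of $\lceil\omega(x)/C\rceil\le p$ consecutive vertices of $X$ starting at the weighted tips $x$ are therefore disjoint. Their total size is $\Omega(hp)$.
\end{proof}

Taking $h=k$ and $A=V(X)$, we see that if $G$ is $k$-connected and $k\ge100$, then
\begin{equation}\label{eq:short}
\text{every path in $G-X$ has at most $\ell/\alpha$ vertices.}
\end{equation}

\begin{lemma}\label{lem:spread}
For every $0<\xi<1$ there is $K$ such that the following holds for all large $k$. Let $G$ be $k$-connected, and partition $X$ into subpaths, called \emph{arcs}, with at most $\lambda$ vertices each. Let $P$ be a path in $H$, and let $E$ be a subpath of $P$ with at least $K\lambda$ vertices. Then there is one of the following:
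\begin{itemize}
\item[(a)] a fan from a vertex of $E$ to $X$ with at least $(1-\xi)k$ tips, all in distinct arcs;
\item[(b)] a fan from $E$ to $X$ that avoids $P-E$ and has $2k$ tips, all in distinct arcs.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that (a) fails. For each $v\in V(E)$, take a fan of $k$ paths from $v$ to $X$. In each direction along $P$, remove the two paths that meet $P$ farthest from $v$. Call a remaining path \emph{doubled} if another remaining path of its fan ends in the same arc. Each fan has at least $\xi k-4$ doubled paths.

Call a block of $H$ \emph{large} if it has a cycle longer than $2\lambda$. A doubled path and its partner form an ear with both ends in one arc. By~\eqref{eq:block}, this ear has at most one vertex in any large block. So no doubled path has an edge in a large block.

We claim that a doubled path $L$ from $v$ meets $P$ only within distance $12\lambda$ of $v$. Otherwise, let $u$ be its farthest vertex in an offending direction, and let $P'$ be the part of $P$ from $u$ onwards. The two paths removed for this direction also meet $P'$. Cut all three paths at their first vertices on $P'$. They lie in one block, together with $P[v,u]$ and the subpath of $P'$ spanned by their ends. Contracting this last subpath and applying Theorem~\ref{thm:sixth} shows that the block is large. This contradiction proves the claim.

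Put $\beta=\alpha\xi/7$. Choose $\lceil2/\beta\rceil$ subpaths of $E$ with $\lambda$ vertices each, at distance at least $30\lambda$ from each other and from the ends of $E$. Consider doubled paths from two different subpaths. Their vertices on $P$ are at least $6\lambda$ apart. They cannot enter the same component of $H-P$, since an entering edge would then lie on a cycle longer than $2\lambda$. So they are disjoint in $H$. They also end in different arcs. Otherwise, after replacing one by its partner if the tips coincide, we would obtain an ear longer than $6\lambda$ with both ends in one arc.

Fix one chosen subpath $J$. We show that the union of its doubled paths contains a fan from $J$ with at least $\beta k$ tips in distinct arcs. If not, Menger's theorem gives fewer than $\beta k$ objects, each an arc or a vertex of $H-J$, that meet all these paths. Every vertex of $J$ then has a fan with at least $\xi k/2$ tips in these arcs. Lemma~\ref{lem:volume} gives $3\lambda\beta k\ge\alpha\xi k\lambda/2$, which is false.

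Take the union of these fans over all $J$, and start each path at its last vertex on $P$. This gives (b).
\end{proof}

\section{The asymptotic result and its stability}\label{sec:asym}
We need two paths whose fans do not interfere with each other. The following lemma provides them.

\begin{lemma}\label{lem:separate}
For every $C\ge1$ there are integers $r,j,N$ with the following property. Let $z\ge2$, and let $H$ have no path on more than $CNz$ vertices. Let $Q,E_1,\dots,E_r$ be disjoint paths in $H$, where each $E_i$ is divided into $N$ subpaths with $z$ vertices, called \emph{zones}. Then, for some $i$, fewer than $N/3$ zones of $E_i$ are joined to $Q$ by $j$ disjoint paths.
\end{lemma}

\begin{proof}
Choose $r$ large in terms of $C$. Put $j=j(1/(100r),r)+2r$, using Corollary~\ref{cor:amp}, and put $N=100j$. Suppose that the conclusion fails. Give weight $1$ to the edges of the zones joined to $Q$ by $j$ disjoint paths, and weight $0$ to all other edges. The total weight $w$ is at least $rNz/6$. A path of weight $jz$ in $H-Q$ meets at least $j$ of these zones. Any set of fewer than $j$ vertices misses one of them, and so does not separate the path from $Q$.

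Starting with the $E_i$, we maintain $r$ disjoint paths that meet $Q$ only at their ends. Suppose that one has weight greater than $jz$ and an end outside $Q$. Let $I$ be a subpath of weight $jz$ at this end. There are $j$ disjoint $(I,Q)$-paths; ignore the at most $2r$ that end at used vertices of $Q$. Join our paths by $r-1$ auxiliary forced edges into one path ending with $I$. Apply Corollary~\ref{cor:amp}(2), disregarding the weight of $I$, and delete the auxiliary edges. This moves the chosen end to $Q$, preserves all other ends, and loses weight at most $jz+w/(100r)$.

After at most $2r$ steps, the paths with both ends on $Q$ have total weight at least $w-w/50-3rjz\ge rNz/12$. Each has weight at most $CNz$, so at least $r/(24C)$ of them have weight at least $Nz/24$. By Ramsey's theorem, more than $24C$ of these span subpaths of $Q$ that are pairwise disjoint, pairwise nested, or pairwise crossing. In each case, they can be joined in order along $Q$ into one path. It has more than $CNz$ edges, a contradiction.
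\end{proof}

From now on, $G$ is $k$-connected and $k$ is large in terms of all fixed constants.

\begin{definition}
Let $X$ be a longest cycle. A vertex of $G-X$ is \emph{$\gamma$-good for $X$} if it has a fan to $X$ with at least $(1-\gamma)k$ tips, such that at most $\gamma k$ gaps have length outside $[(1-\gamma)\ell,(1+\gamma)\ell]$.
\end{definition}

\begin{lemma}\label{lem:good}
For every $0<\gamma<1/100$ there is $n$ such that the following holds for all large $k$. If $X$ is a longest cycle, then $G-X$ does not contain $n$ disjoint oriented paths $P$, each satisfying one of these conditions:
\begin{itemize}
\item[(i)] $|P|+2\ge(1+\gamma)\ell$;
\item[(ii)] $|P|+2\ge(1-\gamma^2/100)\ell$, and none of the first $\lceil\gamma\ell\rceil$ vertices of $P$ is $\gamma$-good for $X$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that there are many such paths. We may assume that they all satisfy the same condition. Put $H=G-X$ and $\xi=\gamma^2/1000$, and orient $X$. Implicit constants depend only on $\gamma$. Take $r,j,N$ from Lemma~\ref{lem:separate} with $C=2/(\alpha\xi)$, take $K$ from Lemma~\ref{lem:spread}, and let $\ell_1$ be a large constant.

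\medskip\noindent\textbf{Step 1: fans with common short gaps.}
Suppose first that $\ell\ge\ell_1$. At each end of each path, take an \emph{end region} consisting of $N$ zones. Each zone consists of $4j$ consecutive \emph{parts} with $p=\lfloor\xi\ell/(4jN)\rfloor$ vertices each. Partition $X$ into arcs with $\lambda=\lfloor p/K\rfloor$ vertices, one of which may be shorter. For each part, fix a fan given by Lemma~\ref{lem:spread}. If $\ell<\ell_1$, let each end region be a single vertex, forming a single part. Put $\lambda=1$ and take any fan of $k$ paths from this vertex. In both cases $\lambda=\Omega(\ell)$ and $\lambda-1\le\xi\ell$.

Each fan has at least $(1-\xi)k$ tips. It therefore has at least $\xi k$ gaps of length at most $(1+3\xi)\ell$. Under (ii), each fan from the first end region even has $\xi k$ gaps of length at most $(1-\gamma^2/10)\ell$. This is clear if it has $2k$ tips. For a fan from a vertex, suppose otherwise, and let $t$ gaps be longer than $(1+\gamma)\ell$. Then
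\[
(1-2\xi)(1-\gamma^2/10)k+\gamma t\le k,
\]
so $t\le\gamma k/2$. The vertex would be $\gamma$-good, contrary to (ii).

For each fan, record the ordered pairs of arcs containing the ends of these short gaps, using the stronger bound where it applies. Call these pairs its \emph{slots}. There are $O(k)$ possible slots, and each fan has at least $\xi k$ of them. Number the parts of all paths in the same way. For each path, the product of the slot sets of its parts has density $\Omega(1)$ in a common product space. By convexity, for any constant $n_1$, a sufficiently large family contains $n_1$ paths such that every collection of corresponding parts has $\Omega(k)$ common slots.

\medskip\noindent\textbf{Step 2: two independent paths.}
We find two of these paths, $P$ and $P'$, a pair of corresponding parts at each end, and a set $W$ of $O(1)$ vertices. The set $W$ will avoid the four parts and separate each of them from the other path in $H$.

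Let $\ell\ge\ell_1$. By~\eqref{eq:short} and Lemma~\ref{lem:separate}, for each path $Q$, fewer than $r$ end regions of other paths have $N/3$ zones joined to $Q$ by $j$ disjoint paths. If $n_1>2r+1$, there are paths $P,P'$ for which none of the four end regions has this property with respect to the other path. At each end, choose corresponding zones that are each separated from the other path by fewer than $j$ vertices. Let $W$ be the union of the four separators. Since $|W|<4j$, the chosen zones contain corresponding parts that avoid $W$.

Let $\ell<\ell_1$. While all remaining paths lie in one component, delete a longest path of this component, and drop the paths that it meets. Any two longest paths of a connected graph meet, so the deleted paths get strictly shorter. By~\eqref{eq:short}, at most $(\ell_1/\alpha)^2$ vertices are deleted. If $n_1$ is large, we end with two paths in different components, as required.

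Remove the fan paths that meet $W$. Then $P$ and its two fans are disjoint, outside $X$, from $P'$ and its two fans.

\medskip\noindent\textbf{Step 3: crossing ears.}
Give weight $1$ to the edges of $P$ between its end regions. We use Corollary~\ref{cor:amp}(2) with $\varepsilon=\alpha\xi$, so by~\eqref{eq:short} each application loses weight at most $\xi\ell$. If both fans of $P$ start at single vertices, apply it first at one end and then at the other. If a fan is of type (b), extend the path directly along any one of its paths. This leaves the other end region intact, and we apply the corollary there. It follows that all but $O(k)$ pairs of tips, one from each fan, are joined by an ear of length at least $|P|+2-4\xi\ell$. This ear lies in the union of $P$ and its fans. The same holds for $P'$.

There are $\Omega(k^2)$ ways to choose a common slot at each end. We can therefore find ears from $x$ to $y$ for $P$, and from $x'$ to $y'$ for $P'$, as follows. The vertices $x,x'$ lie in the first and second arcs of one slot, and $y,y'$ lie in those of the other. The forward subpaths $X[x,x']$ and $X[y,y']$ are disjoint; this condition excludes only $O(k)$ choices. Replacing these two subpaths by the two ears gives a single cycle. Under (i), its length exceeds $c$ by at least
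\[
\bigl(2(1+\gamma)-8\xi-2(1+3\xi)-4\xi\bigr)\ell>0.
\]
Under (ii), it exceeds $c$ by at least
\[
\bigl(2(1-\gamma^2/100)-8\xi-(1-\gamma^2/10)-(1+3\xi)-4\xi\bigr)\ell>0.
\]
Both are contradictions.
\end{proof}

Let $X,Y$ be longest cycles, and put $S=V(X)\cap V(Y)$. The \emph{segments} of $X$ or $Y$ are its subpaths between consecutive vertices of $S$. A segment is \emph{$\gamma$-regular} if it has the following two properties. Its length lies in $[(1-\gamma)\ell,(1+\gamma)\ell]$. Within distance $\lceil\gamma\ell\rceil$ of each end, it has an internal vertex that is $\gamma$-good for the other cycle.

\begin{cor}\label{cor:regular}
Fix $0<\gamma<1/100$, and let $k$ be large. If $|S|<k$, then each of $X,Y$ has at least $(1-\gamma)k$ segments that are $\gamma$-regular, and at most $\gamma k$ other segments.
\end{cor}

\begin{proof}
Put $\gamma_1=\gamma^3/1000$, and consider the interiors of the segments of $Y$. By~\eqref{eq:short}, every segment has length $O(\ell)$. By Lemma~\ref{lem:good}(i), all but $O(1)$ have length at most $(1+\gamma_1)\ell$. If $t$ segments are shorter than $(1-\gamma^2/100)\ell$, then
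\[
k\le(1+\gamma_1)|S|-t\gamma^2/100+O(1).
\]
Hence $|S|\ge(1-2\gamma_1)k$ and $t\le\gamma k/5$. By Lemma~\ref{lem:good}(ii), applied in both orientations, all but $O(1)$ of the remaining segments are $\gamma$-regular. The argument for $X$ is the same.
\end{proof}

This already shows that any two longest cycles share at least $(1-o(1))k$ vertices.

\section{Closing paths into a cycle}\label{sec:close}
From now on, fix $\gamma=10^{-5}$, and write \emph{good} and \emph{regular} for $\gamma$-good and $\gamma$-regular. The next lemma is a form of the classical crossing argument behind Dirac's theorem, with fans in place of edges.

\begin{lemma}\label{lem:close}
Let $Z$ be a longest cycle. Let $F\subseteq G$ be a union of $r\ge1$ disjoint nontrivial paths whose ends are good for $Z$. Suppose that $F$ contains at most $q$ disjoint nontrivial subpaths of $Z$ of total length at least $c-2q\ell$, where $q+r\le7$. Then
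\[
|E(F)|\le c+r\bigl((1+2\gamma)\ell-2\bigr).
\]
\end{lemma}

\begin{proof}
Take a counterexample with $r$ minimum, and call the given subpaths of $Z$ the \emph{bulk}. Give weight $1$ to at most $15\ell$ other edges of $F$, chosen so that these edges and the bulk already violate the bound. Join the paths of $F$ by $r-1$ auxiliary edges into an $(a,b)$-path $R$.

We shall find a cycle through all auxiliary edges that omits at most one subpath of the bulk, of length at most $(1+\gamma)\ell$. Compared with the bulk and the weighted edges, it will have a net loss of at most $(1+2\gamma)\ell-2$ edges of $G$. If $r=1$, this cycle is longer than $Z$. Otherwise, deleting the auxiliary edges gives a counterexample with parameters $r-1$ and $q+1$. Either outcome is a contradiction.

Let $K$ be a longest bulk path, so that $|K|\ge c/7$. Fix fans $\Phi_a,\Phi_b$ showing that $a$ and $b$ are good. Call a gap \emph{normal} if its length is in $[(1-\gamma)\ell,(1+\gamma)\ell]$. In each fan, the other gaps have total length at most $3\gamma c$. So at least $k/8$ normal gaps of $\Phi_a$ start on $K$ at distance more than $2\ell$ from its ends. Their starting tips are at least $(1-\gamma)\ell$ apart. At most $5\gamma k$ of these tips lie on gaps of $\Phi_b$ that are not normal. This leaves a set $A$ of at least $k/10$ tips of $\Phi_a$, each having a tip of $\Phi_b$ within distance $(1+\gamma)\ell$ strictly on each side.

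Replace each bulk path in $R$ by a single edge. Declare these edges and the auxiliary edges forced. Keep only the fan paths with tips in the interior of $K$, and let each fan have its own copies of its tips. Let $J$ be the union of $R$ and the two fans. Put $\varepsilon=\gamma/30$ and $j=j(\varepsilon,7)$.

If $a$ and $b$ are adjacent in $J$, or are joined by $j$ internally disjoint paths, then some cycle contains the forced edges and loses weight at most $\gamma\ell$. Since $\ell\ge2$, this suffices. Otherwise, a set of fewer than $j$ other vertices separates $a$ from $b$. Add the ends of $K$ to it, and call the result $W$. Remove the fan paths meeting $W$, and let $U$ be the component of $J-W$ containing $a$. Now $\Phi_a$ lies in $U$, and $\Phi_b$ avoids $U\cup W$.

For all but $O(1)$ tips $x\in A$, Corollary~\ref{cor:amp}(2) gives a $(b,x)$-path $R_x$ in $R\cup\Phi_a$. It contains the forced edges and loses weight at most $\gamma\ell/2$. The vertices of $W$ cut $R_x$ into subpaths. Each either has its interior in $U$, or is a subpath of $R$ determined by its ends. Record the sequence of vertices of $W$ on $R_x$, and which of the subpaths meet $U$. There are $O(1)$ possible records, so $\Omega(k)$ tips share one. Fix this record. Let $z_1,z_2$ be the ends of $K$ in the order in which they occur, and let $w$ be the last vertex of $W$.

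Form a path $R^*$ from $z_2$ to $b$ as follows. Take $R_x[z_2,w]$, then a new forced edge $wz_1$, and then $R_x[z_1,b]$. Replace each subpath through $U$ by a forced edge. The path $R^*$ is the same for all tips with our record, and it has at most $j+10$ forced edges. Apply Corollary~\ref{cor:amp}(2) to $R^*$ and $\Phi_b$. For all but $O(1)$ tips $y$, we obtain a $(z_2,y)$-path that contains the forced edges and loses weight at most $\gamma\ell/2$.

Choose $x$ with our record so that the next tip $y$ of $\Phi_b$ from $x$ towards $z_2$ is neither removed nor exceptional. This is possible because each $y$ arises from at most three tips of $A$. In the $(z_2,y)$-path, restore the subpaths of $R_x$ through $U$ and the bulk paths other than $K$. Replace the new edge $wz_1$ by $R_x[w,x]\cup K[x,z_1]$, and add $K[y,z_2]$. The result is a cycle. It omits only $K[x,y]$ from the bulk and loses weight at most $\gamma\ell$. It also contains two fan edges, at $x$ and $y$, that were not counted before. Its net loss is at most $(1+2\gamma)\ell-2$, as required.
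\end{proof}

\section{Completing the proof of Theorem~\ref{thm:main}}\label{sec:complete}
Let $X,Y$ be oriented longest cycles, and suppose that $S=V(X)\cap V(Y)$ has at most $k-3$ vertices. Then $G-S$ is $3$-connected. By Corollary~\ref{cor:regular}, at most $2\gamma k$ segments are not regular. Call a regular segment \emph{typical} if every segment sharing an end with it is regular. Each cycle has at least $(1-15\gamma)k$ typical segments.

For $Z\in\{X,Y\}$, let $Z'$ be the other cycle. The typical segments of $Z$ and the regular segments of $Z'$ are \emph{$Z$-admissible}. Let $G_Z$ be obtained from $G-S$ by deleting the interiors of the segments of $Z$ that are not typical. An internal vertex of a segment divides it into two \emph{legs}, an initial one and a terminal one.

\begin{lemma}\label{lem:gain}
Let $N$ be a nontrivial path in $G_Z$ whose ends $z_1,z_2$ lie on $Z$-admissible segments $T_1,T_2$.
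\begin{itemize}
\item[(1)] Suppose that $T_1\ne T_2$ and that the interior of $N$ meets no $Z$-admissible segment. Let $L_i$ be a leg at $z_i$ of length at least $\ell/3$. If $T_1,T_2$ are both segments of $Z$, assume also that the legs are both initial or both terminal. Then $|L_1|+|N|+|L_2|\le(1+25\gamma)\ell$.
\item[(2)] Let $P\notin\{T_1,T_2\}$ be $Z$-admissible, and suppose that the interior of $N$ meets no $Z$-admissible segment other than $P$. If all legs at $z_1$ and $z_2$ have length at least $\theta\ge\ell/3$, then $|N|+2\theta\le(1+25\gamma)\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $Q=L_1\cup N\cup L_2$. In (2) we choose the legs ourselves. If $T_1=T_2$, choose the two disjoint legs. If $T_1,T_2$ are distinct segments of $Z$, choose the initial legs. The other choices are made below.

Call $T_1,T_2$, and also $P$ in (2), \emph{used}. Delete from $Z$ the edges and interiors of its used segments. If there are none, delete one typical segment of $Z$ that shares no end with a used segment. Let $u\le3$ be the number of deleted segments. Now add $Q$. A leg on $Z$ stays \emph{attached} to its end in $S$. A leg on $Z'$ is cut back to the good vertex near that end, with one exception described below.

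Some vertices of $S$ now have degree less than two. We restore their degrees with \emph{tails}. A tail runs from such a vertex along an unused segment of $Z'$ to the good vertex near its other end. These segments are regular because the deleted segments are typical. We check that distinct unused segments can be chosen. This is clear if no segment of $Z$ is used. Otherwise there are three cases.
\begin{itemize}
\item No segment of $Z'$ is used. Only the initial end of $P$ can need two tails. If it does, it takes both its segments. The other vertices take the segments leading away from it, towards a fixed vertex of $S$ that needs no tail. If no vertex needs two tails, each takes its outgoing segment.
\item One segment of $Z'$ is used. If $P$ and some $T_i$ are segments of $Z$ with a common end, choose the leg of $T_i$ leading to that end. Then no vertex needs two tails. Each takes the segment leading away from the used one, towards a fixed vertex of $S$ that needs no tail.
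\item Two segments of $Z'$ are used. Name the ends $s,s'$ of the used segment of $Z$ so that $s'$ has an unused segment of $Z'$, and give this segment to $s'$. If $s$ is an end of some $T_i$, choose the leg leading to $s$ and attach it; here we take $T_i$ on $Z$ if possible. Otherwise both segments of $Z'$ at $s$ are unused, and one remains for $s$.
\end{itemize}

If $T_1=T_2$ is the only deleted segment, we have replaced it by $Q$, so $|Q|\le(1+\gamma)\ell$. In all other cases the resulting graph $F$ has no cycle. Indeed, if both legs are attached, then either $Q$ replaces one of two deleted segments, or it joins different components of what remained of $Z$.

Let $v$ legs be attached. Then $F$ has $2u-v$ tails, and consists of $r=u-v+1\le4$ paths whose ends are good for $Z$. Each of the $2r$ ends was cut back by at most $\gamma\ell+1$ edges. Hence
\[
|E(F)|\ge c-u(1+\gamma)\ell+|Q|+(2u-v)(1-\gamma)\ell-2r(\gamma\ell+1).
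\]
Lemma~\ref{lem:close} with $q=3$ now gives $|Q|\le\ell+(3u+4r)\gamma\ell\le(1+25\gamma)\ell$.
\end{proof}

\begin{proof}[\normalfont\textbf{Proof of Theorem~\ref{thm:main}}]
We derive a contradiction in the setting above. Put $\eta=10^{-3}=100\gamma$. A \emph{contact} of a segment $P$ is a path from an internal vertex $z$ of $P$ to an internal vertex of another segment, with no internal vertex on $X\cup Y$. It is \emph{central} if both legs $L$ at $z$ satisfy $|L|+1/2\le(1/2+\eta)\ell$. Call a typical segment of $Y$ \emph{quiet} if all its contacts are central.

\medskip\noindent\textbf{Step 1: at least $k/2$ segments are quiet.}
Let a typical segment $P$ of $Y$ have a non-central contact to a segment $T$. Choose $Z$ so that $T$ is a segment of $Z'$. If $T$ is regular, then the contact and the longer leg at each of its ends have total length greater than $(1+\eta-\gamma)\ell$. This contradicts Lemma~\ref{lem:gain}(1). So $T$ is not regular.

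Suppose that three typical segments of $Y$ have non-central contacts to the same $T$. For two of them, the longer legs are both initial or both terminal. The two contacts and the interior of $T$ contain a path in $G_Z$ joining these legs. The total length exceeds $(1+2\eta)\ell$, again contradicting Lemma~\ref{lem:gain}(1). Thus at most $4\gamma k$ typical segments of $Y$ are not quiet.

\medskip\noindent\textbf{Step 2: a long cycle at each quiet segment.}
Let $P$ be quiet. Since $G-S$ is connected, $P$ has a contact. This contact is central, so $(1-\gamma)\ell+1\le(1+2\eta)\ell$, and hence $\ell\ge400$.

Let $b$ be the last internal vertex of $P$, and let $u$ be the vertex $\lceil0.3\ell\rceil$ steps before it. In $G-S$, take a fan of three paths from $b$ to the vertices of $X\cup Y$ outside $S\cup P(u,b]$. No contact starts in $P(u,b]$, so all three tips lie on $P$. Contract the internal vertices of $P$ up to $u$, and apply Theorem~\ref{thm:sixth} to the union of $P[u,b]$ and this fan. We obtain a cycle $D_P$ in $G-S$ that contains at least $\ell/20$ edges of $P$ and meets no other segment.

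\medskip\noindent\textbf{Step 3: separating this cycle.}
Let $Z\in\{X,Y\}$. Suppose that $G_Z$ has two disjoint paths from $D_P$ to the union of the $Z$-admissible segments other than $P$. Let $z_1,z_2$ be their ends on these segments. The two paths and the longer part of $D_P$ between them form a $(z_1,z_2)$-path $N$ with $|N|\ge\ell/40$.

From $z_i$, follow its path and then $D_P$ to the first vertex $z$ of $P$. A contact of $P$ starts at $z$, so both legs at $z$ have length at least $(1/2-\eta-\gamma)\ell$. By Lemma~\ref{lem:gain}(1), no leg at $z_i$ is longer than $(1/2+2\eta)\ell$. Hence every leg at $z_i$ has length at least $(1/2-3\eta)\ell$. Lemma~\ref{lem:gain}(2) now gives $1/40-6\eta\le25\gamma$, which is false.

So there is a set $W_Z(P)$ of at most one vertex that separates $D_P$ from the other $Z$-admissible segments in $G_Z$. Let $U_Z(P)$ be the component of $G_Z-W_Z(P)$ containing $D_P-W_Z(P)$. It meets $P$ and no other $Z$-admissible segment.

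\medskip\noindent\textbf{Step 4: counting.}
We claim that, for fixed $Z$, no vertex lies in $U_Z(P)$ for three quiet segments $P_1,P_2,P_3$. Suppose otherwise. For $i\ne i'$, the connected graph $U_Z(P_i)$ meets $U_Z(P_{i'})$ but is not contained in it. So $W_Z(P_{i'})$ is a single vertex $w_{i'}$, which lies in $U_Z(P_i)$. In particular $w_2\ne w_3$. Take a shortest path in $U_Z(P_1)$ from $P_1$ to $\{w_2,w_3\}$, and say that it ends at $w_2$. It avoids $w_3$ and ends in $U_Z(P_3)$, so it lies in $U_Z(P_3)$. Then $U_Z(P_3)$ meets $P_1$, a contradiction.

Let $P$ be quiet. Since $G-S$ is $3$-connected, it has a path from $D_P$ to another segment that avoids $W_X(P)\cup W_Y(P)$. Stop it at the first segment $T\ne P$ that it meets, and choose $Z$ so that $T$ is a segment of $Z'$. The path lies in $U_Z(P)$. Hence $T$ is not $Z$-admissible, so it is not regular. As $|W_Z(P)|\le1$, the component $U_Z(P)$ contains the first or the last internal vertex of $T$.

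There are at most $4\gamma k$ such vertices, and each determines $Z$. By the claim, at most $8\gamma k$ segments are quiet. This contradicts Step~1 and proves the theorem.
\end{proof}

\section{Concluding remarks}
\subsection{Hippchen's conjecture up to an additive constant}
Hippchen~\cite{Hip} conjectured that two longest paths of a $k$-connected graph have at least $k$ common vertices. The bound $\lfloor k/600\rfloor$ was proved in~\cite{MNZ} by a reduction to cycles from~\cite{GV}. The same reduction gives the following.

\begin{thm}
For every $k\ge k_0$, any two longest paths of a $k$-connected graph have at least $k-2$ common vertices.
\end{thm}

\begin{proof}
Add a vertex adjacent to all others. The new graph is $(k+1)$-connected, and the two paths extend to longest cycles through the new vertex. By Theorem~\ref{thm:main}, these cycles share at least $k-1$ vertices.
\end{proof}

\subsection{The last two vertices}
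We have not proved Conjecture~\ref{conj:smith}, and the constant $k_0$ given by our proof is very large. For large $k$, only the cases $|S|=k-2$ and $|S|=k-1$ remain. Corollary~\ref{cor:regular}, Lemma~\ref{lem:gain} and Step~1 of the final proof apply in these cases too. Thus, in a counterexample with large $k$, almost all segments have nearly the same length, and all their contacts start near their midpoints. Steps~2 and~4 use the $3$-connectivity of $G-S$ to gain a fixed fraction of $\ell$. Joining two segments at their midpoints may gain only one edge, which is less than the loss allowed in Theorem~\ref{thm:amp}. The remaining cases therefore seem to require an exact exchange argument.

\end{document}
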